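# Mixing time and cutoff for the labelled exclusion process in dimension two and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $n$ labelled particles on the torus $(\mathbb Z/N\mathbb Z)^d$, $d\ge2$, which jump at rate one to empty neighbouring sites and can never swap places. When the density tends to $\rho\in(0,1)$, we prove that the total variation distance to equilibrium falls from $1$ to $0$ at time $N^2\log n/(8\pi^2D(\rho))$, where $D(\rho)$ is the self-diffusion coefficient of a tagged particle. For the hard-core lattice gas, this answers the question on the relaxation of a gas that motivated Lacoin's study of the adjacent transposition shuffle.

## 1. Introduction

### 1.1. From a deck of cards to a gas

How long does a gas of distinguishable particles take to forget where each of them started? Lacoin [La] gave this question as a motivation for the adjacent transposition shuffle, for which he proved the cutoff conjectured by Wilson [W04]. He also named two reasons why the shuffle is only a toy model of a gas: it lives in dimension one, and its particles move by swapping places.

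Cutoff has since been proved for the shuffle on a cycle [De] and with inhomogeneous rates [TY]. It is also known for the unlabelled exclusion process on tori of any dimension, by work of Chen [Ch] and of Hermon, Kozma and Salez [HKS]. All these processes can be built from random swaps of neighbouring sites. A single card then performs a random walk, whose spectral gap gives the mixing time.

In this paper we remove both simplifications. Our particles live in dimension $d\ge2$, and they have to go around each other.

### 1.2. The labelled exclusion process

In this model the motion of one particle is not Markovian. Kipnis and Varadhan [KV] showed that it is diffusive, with a coefficient that is characterized by a variational formula [Sp] and has no known closed form. Even with two colours instead of $n$ labels, the system is of non-gradient type; its hydrodynamic limit is due to Quastel [Qu]. The rates are also degenerate, since nothing moves in a region without empty sites.

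The order of the spectral gap is known for finitely many colours [Qu, NS]. With a single empty site the model is the fifteen puzzle, whose mixing time is known up to constants [MR, CH]. To our knowledge, neither cutoff nor the asymptotics of the mixing time was known at any density $\rho\in(0,1)$. We establish both, at all these densities.

## 2. Model and result

### 2.1. The labelled gas

Fix $d\ge2$ and set $\mathbb T=(\mathbb Z/N\mathbb Z)^d$ and $V=N^d$. Let $n=n(N)$ satisfy $n/V\to\rho\in(0,1)$. A configuration $\sigma=(x_1,\dots,x_n)$ is a list of distinct sites. Its *environment* $\eta\in\{0,1\}^{\mathbb T}$ marks the occupied sites. Empty sites are called *holes*.

Let $\sigma^{xy}$ be obtained by exchanging the contents of $x$ and $y$, and set $\nabla_{xy}u(\sigma)=u(\sigma^{xy})-u(\sigma)$. The generator is
$$\mathcal Lu=\sum_b c_b\nabla_bu,\qquad c_{\{x,y\}}=\mathbf 1\{\eta_x\ne\eta_y\},$$
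where $b$ runs over nearest-neighbour bonds. The uniform measure $\mu$ is reversible, and $\eta$ evolves as the simple exclusion process. Let $P^\sigma_t$ be the law at time $t$ started from $\sigma$, and define
$$T^N_{\rm mix}(\varepsilon)=\inf\Big\{t\ge0:\ \max_\sigma\|P_t^\sigma-\mu\|_{\rm TV}\le\varepsilon\Big\}.$$

### 2.2. Self-diffusion and the total variation cutoff

The environment seen from a particle is an element $\xi$ of $\{0,1\}^{\mathbb Z^d_*}$, where $\mathbb Z^d_*=\mathbb Z^d\setminus\{0\}$. Let $\mathsf E$ denote expectation under the Bernoulli product measure of density $\rho$. A jump of the particle by a unit vector $\mathbf e$ turns $\xi$ into $\xi^{\mathbf e}$, where $\xi^{\mathbf e}_y=\xi_{y+\mathbf e}$ for $y\neq-\mathbf e$ and $\xi^{\mathbf e}_{-\mathbf e}=\xi_{\mathbf e}$. The self-diffusion coefficient is
$$D(\rho)=\inf_g\frac12\,\mathsf E\Big[\sum_{\mathbf e}(1-\xi_{\mathbf e})\big(\mathbf e\cdot\mathbf e_1+g(\xi^{\mathbf e})-g(\xi)\big)^2+\sum_{b\subset\mathbb Z^d_*}\big(g(\xi^b)-g(\xi)\big)^2\Big].\tag{2.1}$$
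The infimum is over *local* functions, meaning those that depend on finitely many sites. It is known that $0<D(\rho)\le1-\rho$; see [KV, Sp].

**Theorem 2.1.** *For every $d\ge2$, $\rho\in(0,1)$ and $\varepsilon\in(0,1)$,*
$$\lim_{N\to\infty}\frac{8\pi^2D(\rho)\,T^N_{\rm mix}(\varepsilon)}{N^2\log n}=1.$$
*The same asymptotics hold if the maximum over $\sigma$ is replaced by the average under $\mu$.*

The unlabelled process mixes at time $N^2\log n/(8\pi^2)$ [Ch, HKS]. Forgetting the labels thus takes longer by the factor $1/D(\rho)\ge1/(1-\rho)$.

### 2.3. Open questions

Our proof does not identify the cutoff window, which we expect to be of order $N^2$. It does not treat the separation distance, or interactions other than exclusion. It also needs a positive density of holes, so it does not cover the fifteen puzzle.

### 2.4. Organization of the paper

Section 3 collects the tools. Section 4 proves the upper bound and Section 5 the lower bound. Two technical proofs are postponed to Appendix A.

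### 2.5. Notation

From now on **time is accelerated by $N^2$**. The Dirichlet form is then
$$\mathcal E(u)=\frac{N^2}2\sum_b\mu\big[c_b|\nabla_bu|^2\big],$$
and $\mathcal E_B$ denotes its restriction to the bonds inside a set $B$. For $k\in\mathbb Z^d$ we set
$$\lambda=4\pi^2D(\rho),\qquad\lambda_k=\lambda|k|^2,\qquad\varphi_k(x)=e^{2\pi\mathrm i\,k\cdot x/N}.$$
We have to prove cutoff at time $\log V/(2\lambda)$.

We write $\xi_a$ for the environment seen from particle $a$, and $\|u\|$ for the norm in $L^2(\mu)$. Densities are taken with respect to $\mu$ and may have mass less than one. The law of the process started from $f\mu$ is $\mathbb P_f$. We set $\operatorname{Ent}f=\mu[f\log f]-\mu[f]\log\mu[f]$.

The constants $C,c>0$ depend only on $d$ and $\rho$, unless a subscript says otherwise. The symbols $O(\cdot)$ and $o(\cdot)$ refer to $N\to\infty$ with all other parameters fixed. Throughout, $N$ is sufficiently large.

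A *box of scale $r$* is a product of intervals with lengths in $[r,2r]$. When $1/\kappa$ is an integer, $\mathcal P_\kappa$ is a partition of $\mathbb T$ into $\kappa^{-d}$ boxes with sides $\kappa N+O(1)$.

## 3. A tool box

### 3.1. Two results from the literature

The first is Salez's log-Sobolev inequality [Sa]. Let $\pi$ be the uniform law on the arrangements of $m$ objects on $m$ sites. Objects of the same type are indistinguishable, and each type has at least $m_0$ objects. Then
$$\operatorname{Ent}_\pi(u^2)\le\frac{C\log(m/m_0)}m\sum_{x,y}\pi\big[(\nabla_{xy}u)^2\big].\tag{3.1}$$

The second concerns the density $q_t$ of the environment at time $t$. Corollaries 4 and 5 of [HKS], combined with the Bernoulli–Laplace eigenvalues $l(V-l+1)/V$, give for any initial condition
$$\|q_t\|^2\le1+\sum_{1\le l\le V/2}\binom Vl e^{-2\gamma_lt}.$$
Here $\gamma_l\ge cl$ for all $l$, and $\gamma_l\ge(4\pi^2-o(1))l$ when $l=o(V)$. Set $\lambda'=4\pi^2(1-\rho/2)$, so that $\lambda'>\lambda$. Splitting the sum at a small multiple of $V$, we get
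$$\|q_t\|^2\le\exp\big(Ve^{-2\lambda't}\big)+e^{-V}\qquad\text{for }t\ge C.\tag{3.2}$$

### 3.2. Typical environments

Let $G$ be the set of $\eta$ such that
$$\Big|\frac1{|B|}\sum_{x\in B}\prod_{y\in A}\eta_{x+y}-(n/V)^{|A|}\Big|\le\frac1{\log N}$$
for every box $B$ of scale at least $N/\log N$ and every set of sites $A\subset[-\log\log N,\log\log N]^d$. The uniform law of $\eta$ is a product measure conditioned on an event of probability at least $1/(V+1)$. The bounded differences inequality and a union bound therefore give
$$\mu(G^c)\le\exp\big(-V/\log^{d+3}N\big).\tag{3.3}$$
For every local $\phi$ and every Riemann integrable $\psi$ on the unit torus, we have, uniformly on $G$,
$$\frac1n\sum_{a=1}^n\psi(x_a/N)\,\phi(\xi_a)=\mathsf E[\phi]\int\psi+o(1).\tag{3.4}$$

Let $\mathbb P_\mu$ be the law of the stationary process. Its jump rate is at most $dN^2V$. Hence, for any set $S$ and any event $E$,
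$$\mathbb P_\mu(S\text{ is visited by time }t)\le(1+dN^2Vt)\,\mu(S),\qquad\mathbb P_f(E)\le\|f\|\,\mathbb P_\mu(E)^{1/2}.\tag{3.5}$$

### 3.3. Exchanging two distant sites

The next lemma is a path comparison in the style of [DSC]. As in [Qu, NS], holes serve as a vehicle for the particles.

**Lemma 3.1.** *Let $B$ be a box of scale $r\ge C$, and let $O_B$ be the event that $B$ contains at least $(1-\rho)|B|/2$ holes. For every function $u$,*
$$\frac1{|B|}\sum_{x,y\in B}\mu\big[\mathbf 1_{O_B}|\nabla_{xy}u|^2\big]\le C(r/N)^2\,\mathcal E_B(u).$$

The proof is in Section A.1. The case $B=\mathbb T$ shows that the chain is irreducible.

### 3.4. Flows and approximate eigenfunctions

Seen from a particle, a *move* $m$ is of one of two kinds. It is a unit vector $\mathbf e$, allowed if $\xi_{\mathbf e}=0$, or a bond of $\mathbb Z^d_*$, allowed if $\xi$ differs at its two ends.

A *form* is a family $\omega=(\omega_m)$ of real functions of $\xi$ that vanish when the move is not allowed and change sign when it is reversed. We require
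$$\|\omega\|^2:=\frac12\sum_m\mathsf E[\omega_m^2]<\infty.$$
A form is *local* if it has finitely many nonzero components, all of them local. We set $(\operatorname{grad}g)_m=g(\xi^m)-g(\xi)$ on allowed moves, and $\operatorname{div}\omega=\sum_m\omega_m$.

On the torus, a *flow* is a family $F=(F_b)$ of complex functions of $\sigma$ with the same vanishing and sign properties. With the same definitions, $\mathcal L=\operatorname{div}\operatorname{grad}$ and
$$\mu[w\operatorname{div}F]=-\frac12\sum_b\mu[F_b\nabla_bw].\tag{3.6}$$
A local form $J$ evaluated at $\xi_a$ gives a flow $J(\xi_a)$.

The following decomposition is in the spirit of Varadhan's non-gradient method, as used in [Qu].

**Proposition 3.2.** *Fix $k\ne0$ and $\epsilon>0$. There are local forms $J,\Theta$ and a local function $\phi$ satisfying*
$$\|J\|^2\le\lambda_k+\epsilon,\qquad\|\Theta\|\le\epsilon,\qquad\mathsf E[\phi^2]\le\epsilon^2,$$
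*for which the following holds. For each label $a$ there are a function $\Phi_a$ and a flow $\mathcal J_a$, given by expressions in $(x_a,\eta)$ that do not depend on $a$, such that*
$$\begin{aligned}
\Phi_a&=\varphi_k(x_a)+O(1/N),\\
\mathcal J_a&=\mathrm i\,\varphi_k(x_a)J(\xi_a)+O(1/N),\\
N\operatorname{grad}\Phi_a-\mathcal J_a&=\mathrm i\,\varphi_k(x_a)\Theta(\xi_a)+O(1/N),\\
N\operatorname{div}\mathcal J_a&=\varphi_k(x_a)\big(\phi(\xi_a)-\lambda_k\big)+O(1/N).
\end{aligned}$$
*The errors are uniform. Both $\operatorname{grad}\Phi_a$ and $\mathcal J_a$ vanish on bonds beyond distance $O(1)$ from $x_a$.*

The proof is in Sections A.2 and A.3.

## 4. Proof of Theorem 2.1: the upper bound

### 4.1. Strategy

Relabelling is an action of the symmetric group $S_n$ that commutes with the dynamics. Let $\Pi_j$ be the orthogonal projection onto the isotypic components whose Young diagram has a first row of length $n-j$. We call its range *level $j$*. Level $0$ consists of the functions of $\eta$. The semigroup $P^G_t$ of the process killed outside $G$ also commutes with relabelling.

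We show that level $j$ decays at a rate of at least $(\lambda-o(1))j$ when $j=o(V)$, and at least $cj$ in general. The idea of treating only the low levels sharply comes from [HKS].

This is not enough by itself. From a bad initial condition, the environment contributes a factor $e^{cV}$ to the $L^2$ norm, and waiting for it to mix would cost a fixed fraction of the total time. We therefore advance in short steps. At each step, a hypercontractive estimate for the labels reduces the factor due to the environment to its current value.

### 4.2. Decomposition of the proof

**Proposition 4.1.** *Let $u$ belong to level $j\ge1$ and vanish outside $G$.*

*(i) We have $\mathcal E(u)\ge cj\|u\|^2$.*

*(ii) For every $\epsilon>0$ there is $\epsilon'>0$ such that $\mathcal E(u)\ge(\lambda-\epsilon)j\|u\|^2$ whenever $j\le\epsilon'V$.*

Define the mixed norms $\|w\|_{2,p}=\big\|\mu(|w|^p\mid\eta)^{1/p}\big\|$.

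**Proposition 4.2.** *If a real function $w$ vanishes outside $G$ and depends only on $\eta$ and on the positions of $j$ given labels, then*
$$\|P^G_1w\|\le(\log N)^{Cj}\,\|w\|_{2,1}.$$

**Proposition 4.3.** *If a real function $f$ vanishes outside $G$, then for $1<p\le2$ and $1\le j\le n/4$,*
$$\|\Pi_jP^G_1f\|^2\le\Big(\frac{\log^CN}{p-1}\Big)^j\|f\|_{2,p}^2.$$

*Proof of the upper bound from Propositions 4.1–4.3.* Fix $\epsilon\in(0,\lambda/4)$ and a corresponding $\epsilon'\le\rho/8$. Set
$$\tau=\sqrt{\log N},\qquad t_m=(m+1)(\tau+1),\qquad p=1+e^{-2(\lambda-2\epsilon)\tau}.$$
Start from any configuration. For $t\ge\tau$, let $f_t$ be the density of $\sigma_t$ on the event that $\eta$ stays in $G$ during $[\tau,t]$. By (3.2), (3.3) and (3.5), its mass is $1-o(1)$ for $t\le\log^2N$. Moreover $\Pi_0f_t\le q_t$.

Set $y_m=\log^+\|f_{t_m}\|$. Proposition 4.2 with $j=n$ gives $y_m\le y_0\le C_0V\log\log N$ for a constant $C_0$. By Propositions 4.1 and 4.3,
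$$\|f_{t_{m+1}}\|^2\le\|q_{t_m}\|^2+\sum_{j\ge1}\big(e^{-2\epsilon\tau}\log^CN\big)^j\,\|f_{t_m}\|_{2,p}^2+e^{-2c\epsilon'V\tau+2y_0}.$$
The geometric series and the last term are both at most $1$. With $\vartheta=2(p-1)/p$, Hölder's inequality gives
$$\|f_t\|_{2,p}\le\|f_t\|_{2,1}^{1-\vartheta}\|f_t\|^\vartheta\le\|q_t\|\,\|f_t\|^{\vartheta}.$$
Using (3.2), we obtain
$$y_{m+1}\le2+Ve^{-2\lambda t_m}+2(p-1)y_m.$$
By induction,
$$y_m\le4+C_0V(\log\log N)\,e^{-2(\lambda-3\epsilon)(\tau+1)m}.$$

Thus $\|f_t\|\le e^5$ at a time $t=\frac{\log V}{2(\lambda-3\epsilon)}+O(\tau)$. After an additional time $\tau$, Proposition 4.1(i) gives $\|f_t-\Pi_0f_t\|=o(1)$. We also have $\mu[q_t-\Pi_0f_t]=o(1)$, and $\|q_t-1\|=o(1)$ by (3.2). The total variation distance therefore tends to $0$, uniformly in the initial condition. Since $\epsilon$ is arbitrary, the upper bound follows. ∎

### 4.3. Proof of Proposition 4.1

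On the diagram with rows $\nu_1\ge\nu_2\ge\cdots$, the sum of all transpositions acts as the scalar $\frac12\sum_i\nu_i(\nu_i-2i+1)$; see [DS]. This is at most $\frac n2(\nu_1-1)$. On level $j$ we thus have
$$\sum_{a<a'}\|u-u\circ(a\,a')\|^2\ge nj\|u\|^2,$$
and Lemma 3.1 with $B=\mathbb T$ gives (i).

For (ii), it suffices to take $j=o(V)$ and prove that $\mathcal E(u)\ge(\lambda-o(1))j\|u\|^2$. The minimizers of $\mathcal E(u)/\|u\|^2$ span an $S_n$-module. By the branching rule, a representation of level $j$ has a nonzero vector fixed by $S_{n-j}$, and none fixed by $S_{n-j+1}$. We may therefore assume that
$$u=u(\eta,x_1,\dots,x_j),\qquad\|u\|=1,\qquad\mathcal E(u)\le\lambda j,\qquad\mathbb E_au=0\quad(a\le j).$$
We call the labels $1,\dots,j$ *tags*. The operator $\mathbb E_a$ averages over $x_a$ with $\eta$ and the other tags fixed. Since $j=o(V)$, the law of large numbers (3.4) also holds for $\mathbb E_a$.

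Set
$$v_{a,k}=\mathbb E_a\big[u\,\overline{\varphi_k(x_a)}\big].$$
These functions vanish outside $G$ and do not depend on $x_a$. Also $v_{a,0}=0$.

*Step 1: finitely many modes suffice.* Let $u_a$ be the average of $u$ over the available positions of $x_a$ within its box of $\mathcal P_\kappa$. On $G$, each box $B$ offers at least $c|B|$ such positions. Writing the variance as a sum over pairs and applying Lemma 3.1, we get
$$\sum_{a\le j}\|u-u_a\|^2\le C\kappa^2\mathcal E(u)\le C\kappa^2j.$$

The step functions at scale $\kappa$ on the unit torus form a finite-dimensional space. There is thus a $K$ such that each of them is within relative $L^2$ distance $\kappa$ of its Fourier truncation to $|k|\le K$. By (3.4), this remains true under $\mathbb E_a$ up to $o(1)$, and these $\varphi_k$ are orthonormal under $\mathbb E_a$ up to $o(1)$. It follows that
$$(1-C\kappa^2-o(1))j\ \le\ S:=\sum_{a\le j}\ \sum_{0<|k|\le K}\|v_{a,k}\|^2\ \le\ (1+o(1))j.\tag{4.1}$$

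*Step 2: integration by parts.* For each of these $k$, let $\mathcal J^k_a$ be the flow of Proposition 3.2, with a small parameter $\epsilon$. Write $v=v_{a,k}$. We have $\|v\|^2=\mu[v\bar u\varphi_k(x_a)]$, and $\|v\phi(\xi_a)\|\le2\epsilon$ by (3.4). Hence (3.6) gives
$$\Big|\lambda_k\|v\|^2-\frac N2\sum_b\mu\big[\mathcal J^k_{a,b}\nabla_b(v\bar u)\big]\Big|\le3\epsilon.$$

Expand $\nabla_b(v\bar u)=v\nabla_b\bar u+\bar u(\sigma^b)\nabla_bv$, and consider the second term. The function $c_b|\nabla_bv|^2$ does not depend on $x_a$. Under $\mathbb E_a$, a given bond is within distance $O(1)$ of $x_a$ with probability $O(1/V)$. By Cauchy–Schwarz, the second term therefore contributes $O(\sqrt{\mathcal E(v)/V})$.

Since $\mathbb E_a$ is an average of relabellings, it does not increase $\mathcal E$. Hence
$$\mathcal E(v)\le\mathcal E\big(u\,\overline{\varphi_k(x_a)}\big)\le2\mathcal E(u)+O(1)=o(V),$$
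and this contribution is $o(1)$.

Now set
$$F^a_b=\sum_{0<|k|\le K}|k|^{-2}\,v_{a,k}\,\mathcal J^k_{a,b},\qquad F=\sum_{a\le j}F^a,\qquad\|F\|^2=\frac12\sum_b\mu\big[|F_b|^2\big].$$
Summing over $a$ and $k$ with weights $|k|^{-2}$, and applying Cauchy–Schwarz, we obtain
$$\lambda S\le\|F\|\sqrt{\mathcal E(u)}+C_K\epsilon j.\tag{4.2}$$

*Step 3: the flows of different tags rarely meet.* For a given bond $b$, only $O(1)$ of the $F^a_b$ are nonzero. The flow of tag $a$ overlaps another one only if some other tag is within distance $O(1)$ of $x_a$. Under $\mathbb E_a$ this has probability $O(j/V)$, while $|F^a_b|=O(\sum_k|v_{a,k}|)$. Thus
$$\|F\|^2\le\sum_a\|F^a\|^2+o(j).$$

We compute $\|F^a\|^2$ by (3.4). The cross terms between different modes are $o(1)$, because $\varphi_{k-k'}$ has mean zero. Therefore
$$\|F\|^2\le\sum_{a,k}|k|^{-4}(\lambda_k+\epsilon)\|v_{a,k}\|^2+o(j)\le(\lambda+\epsilon)S+o(j).$$
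Insert this and (4.1) into (4.2). Letting $N\to\infty$, then $\epsilon\to0$, then $\kappa\to0$ proves (ii). ∎

### 4.4. Proof of Proposition 4.2

Partition $\mathbb T$ into boxes of scale $N/\log N$. On $G$, each box $B$ contains $n_B\ge cn/\log^dN$ particles. Let $u=P^G_tw$, which depends on the same labels as $w$. We bound the entropy of $u^2$ given $\eta$ in two stages.

Given $\eta$ and the box of every label, the arrangements inside the boxes are independent uniform permutations. By (3.1), tensorization and Lemma 3.1, their contribution is at most $C\mathcal E(u)/\log N$.

The remaining entropy involves only the boxes of our $j$ labels. We have $m(m-1)\cdots(m-l+1)\ge(m/e)^l$ for $l\le m$. Given $\eta$, each possible assignment of these labels to boxes therefore has probability at least $(c/\log^dN)^j$. Hence
$$\mu\big[\operatorname{Ent}(u^2\mid\eta)\big]\le\frac C{\log N}\,\mathcal E(u)+Cj(\log\log N)\|u\|^2.$$
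Jensen's inequality, applied first given $\eta$ and then in $\eta$, bounds the left side from below by $2\|u\|^2\log(\|u\|/\|u\|_{2,1})$.

Next, $\mu(|u|\mid\eta)\le P^G_t\mu(|w|\mid\eta)$, so that $\|u\|_{2,1}\le\|w\|_{2,1}$. The function $y(t)=\log(\|P^G_tw\|/\|w\|_{2,1})$ therefore satisfies
$$y'=-\mathcal E(u)/\|u\|^2\le-c(\log N)\,(2y-Cj\log\log N).$$
Since $y(0)\le\frac j2\log V$, we conclude that $y(1)\le Cj\log\log N$. ∎

### 4.5. Proof of Proposition 4.3

Hypercontractivity on the symmetric group requires a non-concentration assumption; see [FKLM]. Here Proposition 4.2 plays that role, and we reduce the statement to the hypercube.

Let $T$ be a set of $j$ disjoint transpositions of labels. Let $Q_T$ be the orthogonal projection onto the functions that are odd under each of them and invariant under permutations of the other $n-2j$ labels.

The average of $Q_T$ over all $T$ is central. On an irreducible representation $\nu$ of level $j$, it therefore acts as the rank of $Q_T$ divided by $\dim\nu$. Let $\bar\nu$ be the diagram $\nu$ without its first row.

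By Pieri's rule, this rank counts the ways of building $\nu$ from a row of length $n-2j$ by adding $j$ vertical strips of size two. We may add each time one cell to the first row and one cell below it, following any standard tableau of $\bar\nu$. So the rank is at least $\dim\bar\nu$. Since $\dim\nu\le\binom nj\dim\bar\nu$, we get
$$\|\Pi_jP^G_1f\|^2\le\binom nj\operatorname*{avg}_T\|P^G_1Q_Tf\|^2\le(\log N)^{Cj}\binom nj\operatorname*{avg}_T\|Q_Tf\|_{2,1}^2.\tag{4.3}$$
The second inequality is Proposition 4.2 for $2j$ labels.

Fix a set $\mathcal M$ of $\lfloor n/2\rfloor$ disjoint transpositions. The orbits of the group it generates are hypercubes. For $T\subset\mathcal M$, let $\hat f(T)$ be the Walsh coefficient of $f$ on the current orbit. Then $\mu(|Q_Tf|\mid\eta)\le\mu(|\hat f(T)|\mid\eta)$.

On each orbit, Bonami's inequality [Bo] bounds $\sum_{|T|=j}\hat f(T)^2$ by $(p-1)^{-j}$ times the squared $L^p$ norm of $f$. The inequalities of Minkowski and Jensen then give
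$$\sum_{T\subset\mathcal M,\ |T|=j}\|Q_Tf\|_{2,1}^2\le(p-1)^{-j}\|f\|_{2,p}^2.$$
Average over $\mathcal M$, and use $\binom nj\le C^j\binom{\lfloor n/2\rfloor}j$ in (4.3). ∎

## 5. Proof of Theorem 2.1: the lower bound

### 5.1. Strategy

We colour the particles and follow the slowest Fourier modes of the colour. This is the idea of Wilson's method [W04], but our modes are only approximate eigenfunctions. Over a time of order $\log N$, the errors must stay small *relative to the current amplitude*. We show that the $L^2$ norm of the density controls these errors, and that finitely many modes control the $L^2$ norm.

Give each particle a fixed colour $\pm1$. Let $\zeta_x$ be the colour at $x$, with $\zeta_x=0$ at holes. Then $\zeta$ is a Markov process. In this section, $\mu$ denotes its reversible measure under which $\eta$ is uniform and the colours are independent and fair. Lemma 3.1 remains valid, by averaging over the colouring. Set
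$$X_k=V^{-1/2}\sum_x\zeta_x\varphi_k(x).$$

Consider more generally $Y=V^{-1/2}\sum_x\zeta_xw_x(\eta)$. When $\sum_x\eta_x|w_x|^2\le vV$, Hoeffding's inequality gives
$$\mu\big(|Y|\ge h\mid\eta\big)\le4e^{-h^2/(4v)}.\tag{5.1}$$
If this condition holds for every $\eta$, the entropy inequality yields, for real $u$ with $\|u\|=1$,
$$\mu\big[u^2|Y|^2\big]\le Cv\,\big(\operatorname{Ent}(u^2)+1\big).\tag{5.2}$$

### 5.2. The modes control the density

Let $G_\kappa$ be the set of $\zeta$ such that:

- $\eta\in G$ and $|X_0|\le\log N$;
- each $B\in\mathcal P_\kappa$ contains a number $n_B$ of particles with $\big|n_B-n|B|/V\big|\le\sqrt V\log N$;
- each $B\in\mathcal P_\kappa$ contains at least $\rho|B|/4$ particles of each colour.

**Lemma 5.1.** *For every $\theta>0$ there are $\kappa$, $K\ge1$ and $C_1$ with the following property. Set $X=(X_k)_{0<|k|\le K}$. Start from a density $f$, and kill the process outside $G_\kappa\cap\{|X|\le h\}$. Then the density at time $1$ satisfies*
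$$\log\|f_1\|\le e^{-2/\theta}\log^+\|f\|+C_1(h^2+\log^2N).$$

*Proof.* Let $u=f_t/\|f_t\|$. Condition on the numbers of holes and of particles of each colour in every box of $\mathcal P_\kappa$. On the support of $u$, all three proportions are bounded below. By (3.1), tensorization and Lemma 3.1, the conditional entropy of $u^2$ is at most $C\kappa^2\mathcal E(u)$.

The entropy of the counts is at most the mean of $-\log\mu(\text{counts})$ under $u^2\mu$. Stirling's formula gives
$$-\log\mu(\text{counts})\le C_\kappa\log N+C\sum_B\frac{(n_B-n|B|/V)^2+(\sum_{x\in B}\zeta_x)^2}{|B|}.$$
Write each $\mathbf 1_B$ as a combination of the $\varphi_k$ with $|k|\le K$, plus a remainder of mean square at most $v$. We can make $v$ arbitrarily small by increasing $K$. Applying (5.2) to the remainders, we get
$$\operatorname{Ent}(u^2)\le C\kappa^2\mathcal E(u)+C_\kappa(h^2+\log^2N)+C_\kappa v\big(\operatorname{Ent}(u^2)+1\big).$$
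Choosing first $\kappa$ and then $K$, we obtain
$$\operatorname{Ent}(u^2)\le\theta\,\mathcal E(u)+C_1(h^2+\log^2N).$$

Let $y=\log\|f_t\|$. Since $f_t$ has mass at most one, Jensen's inequality gives $\operatorname{Ent}(u^2)\ge2y$. Hence
$$y'=-\mathcal E(u)\le-\theta^{-1}\big(2y-C_1(h^2+\log^2N)\big),$$
and the lemma follows by integration. ∎

### 5.3. The density controls the errors

**Lemma 5.2.** *Fix $k\ne0$ and $\delta>0$. Suppose that $\log^4N\le h^2\le Ve^{-\sqrt{\log N}}$ and that the density $f$ satisfies $\|f\|\le e^{h^2}$. Then, uniformly in $f$ and $h$,*
$$\mathbb P_f\Big(\sup_{t\le1}\big|X_k(t)-e^{-\lambda_kt}X_k(0)\big|>\delta h\Big)=O(h^{-2}).$$

*Proof.* Apply Proposition 3.2 with a small $\epsilon$, and set
$$Z=V^{-1/2}\sum_a\zeta_{x_a}\Phi_a,\qquad F=\sum_a\zeta_{x_a}\big(N\operatorname{grad}\Phi_a-\mathcal J_a\big),\qquad W=NV^{-1/2}\operatorname{div}F.$$
Then
$$N^2\mathcal LZ=-\lambda_kX_k+W+U.$$
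Both $U$ and $Z-X_k$ are of the type considered in (5.1), with $v\le2\epsilon^2$ on $G$.

Given $\eta\in G$, the colours are independent and centred. By (3.4), the conditional mean of $\sum_b|F_b|^2$ is thus at most $(2\epsilon^2+o(1))V$. Define
$$G'=\Big\{\eta\in G,\ \sum_b|F_b|^2\le4\epsilon^2V\Big\}.$$
By the bounded differences inequality and (3.3), the complement of $G'$ has measure at most $2\exp(-V/\log^{d+3}N)$.

Let $u$ be real and supported on $G'$, with $\|u\|=1$. By (3.6) and Cauchy–Schwarz,
$$\big|\mu[u^2W]\big|\le\sqrt{\mathcal E(u)}\,\Big(\frac2V\,\mu\Big[u^2\sum_b|F_b|^2\Big]\Big)^{1/2}\le\epsilon\sqrt{8\,\mathcal E(u)}.$$
For $\beta\in\mathbb R$, the top eigenvalue of $N^2\mathcal L+\beta\operatorname{Re}W$, with killing outside $G'$, is therefore at most $2\epsilon^2\beta^2$. The same holds for $\operatorname{Im}W$. The Feynman–Kac formula and Markov's inequality give, for $t\le1$,
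$$\mathbb P_\mu\Big(\Big|\int_0^tW\,ds\Big|\ge\frac{\delta h}2,\ \text{the process stays in }G'\Big)\le4e^{-c\delta^2h^2/\epsilon^2}.$$

Since $W=O(N\sqrt V)$, a mesh of polynomially many times controls the supremum over $t$. Take $\epsilon$ small enough, and use also (3.5) and (5.1). Outside an event of $\mathbb P_\mu$-probability at most $e^{-4h^2}$, the three quantities $|\int_0^tW|$, $|U|$ and $|Z-X_k|$ then stay below $\delta h$ on $[0,1]$. By (3.5), the exceptional event has $\mathbb P_f$-probability at most $e^{-h^2}$.

The jumps of $Z$ are $O(N^{-1}V^{-1/2})$, so the bracket of its martingale part is $O(1)$. By Doob's inequality, this martingale exceeds $\delta h$ with probability $O(h^{-2})$.

Outside these events,
$$X_k(t)=X_k(0)-\lambda_k\int_0^tX_k\,ds+\Delta(t),\qquad\sup_{t\le1}|\Delta(t)|\le5\delta h.$$
Solving this equation gives $|X_k(t)-e^{-\lambda_kt}X_k(0)|\le10\delta h$. Since $\delta$ is arbitrary, the lemma follows. ∎

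### 5.4. Conclusion

Set $\alpha=e^{-\lambda}/2$, and choose $\theta$ with $e^{-2/\theta}\le\alpha^2/3$. Take $\kappa,K,C_1$ from Lemma 5.1. Fix $A\ge1$ with $4C_1/(\alpha A)^2\le1/3$, and write $\mathbf X=AX$. Let $\Lambda$ be the diagonal matrix with entries $\lambda_k$, and let $\delta>0$ be small.

*The initial law.* Choose $\sigma_0$ uniformly. Colour the particles independently, so that a particle at $x$ has mean colour $s\operatorname{Re}\varphi_{\mathbf e_1}(x)$, where $s=e^{-\sqrt{\log N}}$. With $h_0=s\sqrt V$, the initial density has norm at most $e^{h_0^2}$. With probability $1-o(1)$,
$$X_{\pm\mathbf e_1}(0)=(\rho/2+o(1))h_0,$$
the other components of $X(0)$ are $o(h_0)$, and $|X_0|\le\log N$.

The process stays in $G_\kappa$ up to time $\log^2N$ with probability $1-o(1)$. Indeed, $X_0$ is conserved. The environment is stationary, so its conditions follow from (3.3), Hoeffding's inequality and (3.5). Given $\eta\in G$, the condition on colours fails with $\mu$-probability at most $e^{-c_\kappa V}$, and (3.5) applies again.

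*The errors stay proportional to the amplitude.* Define
$$H_0=Ah_0,\qquad H_{m+1}=\max\big\{|\mathbf X(m+1)|,\ \alpha H_m,\ \log^2N\big\}.$$
Let $E_m$ be the event that $|\mathbf X(0)|\le H_0$, that the process stays in $G_\kappa$ up to time $m$, and that
$$\sup_{t\le1}\big|\mathbf X(l+t)-e^{-\Lambda t}\mathbf X(l)\big|\le\delta H_l\qquad\text{for all }l<m.\tag{5.3}$$
For small $\delta$, we have $H_m\le H_0$ on $E_m$.

We claim that, for every $h$, the density at time $m$ on the event $E_m\cap\{H_m\le h\}$ has norm at most $e^{h^2}$. This is clear for $m=0$, and the event is empty for $h<\log^2N$.

For the induction step, consider the event $E_{m+1}\cap\{H_{m+1}\le h\}$. On it we have $H_m\le h/\alpha$, and hence $|\mathbf X|\le2h/\alpha$ throughout $[m,m+1]$. By Lemma 5.1, the logarithm of the norm at time $m+1$ is at most
$$e^{-2/\theta}\frac{h^2}{\alpha^2}+C_1\Big(\frac{4h^2}{\alpha^2A^2}+\log^2N\Big)\le h^2.$$
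This proves the claim.

Now split $E_m$ according to the dyadic interval $(h/2,h]$ that contains $H_m$. Apply Lemma 5.2 at time $m$ to each piece. The probability that $E_m$ holds and (5.3) fails for $l=m$ is then $O(\log^{-4}N)$. Hence $\mathbb P(E_m)\to1$ for $m=O(\log N)$.

*The slowest modes remain dominant.* Let $u_m$ be the norm of the components of $\mathbf X(m)$ with $|k|=1$, and let $v_m$ be the norm of the others. Set $R=2/\rho$ and $R'=\sqrt{R^2-1}$. With high probability, $H_0\le Ru_0$.

Suppose that $H_m\le Ru_m$, which implies $v_m\le R'u_m$. On $E_{m+1}$,
$$u_{m+1}\ge(e^{-\lambda}-R\delta)\,u_m,\qquad v_{m+1}\le(e^{-2\lambda}R'+R\delta)\,u_m.$$
For small $\delta$, this gives $v_{m+1}\le R'u_{m+1}$ and $\alpha H_m\le Ru_{m+1}$. Thus $H_{m+1}\le Ru_{m+1}$, provided that $u_{m+1}\ge\log^2N$. By induction, with high probability,
$$u_m\ge\frac{H_0}R\,(e^{-\lambda}-R\delta)^m$$
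for as long as the right side is at least $\log^2N$. In particular, $u_m\ge\log^2N$ with high probability at a deterministic time $m\ge(1-C\delta)\log V/(2\lambda)$.

On the other hand, fix any colouring of the labels and let the labelled configuration be uniform. For $|k|=1$ and $a\ne a'$, the mean of $\varphi_k(x_a-x_{a'})$ is $-1/(V-1)$. The mean of $|X_k|^2$ is thus at most $2$, and the corresponding event has probability $o(1)$ at equilibrium, uniformly in the colouring.

It follows that the total variation distance at time $m$, averaged over $\sigma_0$, tends to $1$. Since $\delta$ is arbitrary, Theorem 2.1 is proved. ∎

## Appendix A. Proof of technical results

### A.1. Proof of Lemma 3.1

In a cube of side at least $3$ that contains two holes, every rearrangement of the contents can be obtained by allowed moves. Indeed, with one hole the only invariant is the parity of the fifteen puzzle [W74]. This parity changes when two holes at even distance exchange their roles.

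Fix distinct $x,y,z,z'\in B$, and consider the configurations in which $z$ and $z'$ are holes. We gather the four contents in three legs:

1. The hole at $z$ travels to the hole from $z'$.
2. The two holes travel together to the content of $x$.
3. These three travel together to the content of $y$.

Each leg follows the lattice path that corrects one coordinate after the other. The convoy occupies consecutive sites of its path. It advances by the cyclic shift that sends the content in front of it to its rear. Between legs, it is regrouped inside a cube of bounded size. Each leg displaces the other contents by a bounded distance.

This defines a permutation $\pi$ of the sites, depending only on $(x,y,z,z')$, as a product of at most $Cr$ steps. Each step either moves a hole across a bond or rearranges a bounded cube containing both holes. Applying $\pi$, exchanging the two contents, and undoing $\pi$ turns $\sigma$ into $\sigma^{xy}$.

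Every step preserves $\mu$ and is realized by boundedly many allowed moves in its cube. A given bond takes part in boundedly many steps, and only if it is near one of the three paths. This happens for at most $Cr^{3d+1}$ quadruples. By Cauchy–Schwarz,
$$\sum_{x,y,z,z'\text{ distinct}}\mu\big[(1-\eta_z)(1-\eta_{z'})|\nabla_{xy}u|^2\big]\le Cr^{3d+2}\sum_{b\subset B}\mu\big[c_b|\nabla_bu|^2\big].$$
On $O_B$ there are at least $cr^{2d}$ choices of the two holes, and the lemma follows. ∎

### A.2. Approximation by local forms

Let $\mathcal G$ be the space of gradients of local functions, and $\mathcal Z$ the space of local forms with zero divergence. They are orthogonal, by integration by parts.

**Lemma A.1.** *The sum $\mathcal G+\mathcal Z$ is dense in the space of forms.*

This is a variant of the analysis of closed forms by Landim, Olla and Varadhan [LOV]. We follow them in using the expansion by degree and the Liouville property (a) below.

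*Proof.* Consider the graph whose vertices are the subsets $A\subset\mathbb Z^d_*$ of size $l$, with $A$ joined to $A^b$ for each bond $b$ of $\mathbb Z^d_*$. It is connected because $d\ge2$. The energy of a function $\hat g$ on this graph is
$$\mathcal D_l(\hat g)=\frac12\sum_{|A|=l}\sum_b\big(\hat g(A^b)-\hat g(A)\big)^2.$$
We need two facts.

**(a)** *A function of finite energy is a limit, in energy, of finitely supported functions.*

Lift the function to the $l$-tuples of distinct nonzero sites. Every point of $\mathbb Z^{dl}$ is within bounded distance of such a tuple. Since $d\ge2$, two such tuples at bounded distance are joined by a bounded path of such tuples. These bounds may depend on $l$.

Composing with a nearest-point map thus gives an extension of finite energy to $\mathbb Z^{dl}$. There the claim follows by Fourier transform, because trigonometric polynomials are dense in $L^2(\sum_i|e^{\mathrm i\theta_i}-1|^2d\theta)$. It remains to restrict and symmetrize.

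**(b)** *Fix a unit vector $\mathbf e$. Let $s$ send each site of $\mathbb Z^d_*$ to the next one in the direction $-\mathbf e$. Then*
$$\sum_{|A|=l}\big(\hat g(sA)-\hat g(A)\big)^2\le Cl\,\mathcal D_l(\hat g).$$

Order the sites so that $sy$ precedes $y$, and move the points of $A$ one at a time in this order. The target site is always vacant. The current set and the point being moved determine $A$. The only move that is not across a bond goes from $\mathbf e$ to $-\mathbf e$, and it is a product of boundedly many bond exchanges. Cauchy–Schwarz gives (b).

Now let $\omega$ be orthogonal to $\mathcal Z$. We show that it lies in the closure of $\mathcal G$. Use the orthonormal basis
$$\chi_A=\prod_{y\in A}\frac{\xi_y-\rho}{\sqrt{\rho(1-\rho)}},$$
and let $P_l$ be the projection onto degree $|A|=l$.

*Bond components.* The form whose only component is $\chi_{A^b}-\chi_A$, at the bond $b$, has divergence $\chi_{A^b}-\chi_A$. Its scalar product with $\omega$ is $-\mathsf E[\omega_b\chi_A]$. The sum of such forms along a cycle belongs to $\mathcal Z$. Hence there is a function $\hat g$ on finite sets such that
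$$\mathsf E[\omega_b\chi_A]=\hat g(A^b)-\hat g(A),\qquad\sum_l\mathcal D_l(\hat g)\le\|\omega\|^2.$$
For every local form $J$ with bond components only, it follows that
$$\langle\omega,J\rangle=-\sum_A\hat g(A)\,\mathsf E[\chi_A\operatorname{div}J].\tag{A.1}$$

*Jump components.* Let $\psi$ be local and vanish when $\xi_{\mathbf e}=1$. Consider the form $J$ whose only components are $J_{\mathbf e}=\psi$ and $J_{-\mathbf e}(\xi)=-\psi(\xi^{-\mathbf e})$.

We have $\chi_A(\xi^{-\mathbf e})=\chi_{sA}(\xi)$. The coefficients of $\operatorname{div}J$ therefore sum to zero in each degree. By connectedness, some local form with bond components only has the same divergence as $J$. The difference of the two forms lies in $\mathcal Z$, so (A.1) also holds for $J$.

Define
$$W_l=\sum_{|A|=l}\big(\hat g(sA)-\hat g(A)\big)\chi_A.$$
Then (A.1) reads $\mathsf E[\omega_{\mathbf e}\psi]=\sum_l\mathsf E[W_l\psi]$. Taking $\psi=(1-\xi_{\mathbf e})\chi_A$, we obtain
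$$P_i\omega_{\mathbf e}=\sum_{|l-i|\le1}P_i\big[(1-\xi_{\mathbf e})W_l\big].\tag{A.2}$$

*Truncation.* Let $w_l=(1-l/m)_+$, and define
$$\omega^{(m)}_b=\sum_lw_lP_l\omega_b,\qquad\omega^{(m)}_{\mathbf e}=(1-\xi_{\mathbf e})\sum_lw_lW_l.$$
By (a) and (b), $\omega^{(m)}$ lies in the closure of $\mathcal G$. By (A.2) and (b),
$$\mathsf E\Big[\Big(\omega^{(m)}_{\mathbf e}-\sum_iw_iP_i\omega_{\mathbf e}\Big)^2\Big]\le\frac C{m^2}\sum_{l\le m}l\,\mathcal D_l(\hat g)\le\frac Cm\|\omega\|^2.$$
Thus $\omega^{(m)}\to\omega$ as $m\to\infty$. ∎

### A.3. Proof of Proposition 3.2

Set $p=2\pi k$. Let $\ell$ be the form with $\ell_{\mathbf e}=(p\cdot\mathbf e)(1-\xi_{\mathbf e})$ and no bond components. Let $\omega^*$ be its projection onto $\mathcal G^\perp$. By (2.1) and lattice symmetry,
$$\|\omega^*\|^2=\langle\omega^*,\ell\rangle=\lambda_k.$$

Given $\epsilon_1>0$, Lemma A.1 provides a local $g$ and a form $J\in\mathcal Z$ such that $\Theta=\ell+\operatorname{grad}g-J$ has norm at most $\epsilon_1$. Projecting onto $\mathcal G^\perp$ gives $\|J-\omega^*\|\le\epsilon_1$.

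The local function $\psi=\frac12\sum_{\mathbf e}(p\cdot\mathbf e)J_{\mathbf e}$ has mean $\langle J,\ell\rangle$, which is within $|p|\epsilon_1$ of $\lambda_k$. Let $\bar\psi$ be its conditional expectation given the number of particles in a large cube of $\mathbb Z^d_*$ around the origin. As the cube grows, $\bar\psi\to\mathsf E[\psi]$ in $L^2$.

The exclusion process in this punctured cube is irreducible for each particle number. Hence $\psi-\bar\psi=\operatorname{div}J'$ for a local form $J'$ with bond components only. Set $\phi=\lambda_k-\bar\psi$. For $\epsilon_1$ small and the cube large, $J$, $\Theta$ and $\phi$ satisfy the required bounds.

Evaluating all local objects at $\xi_a$, define
$$\begin{aligned}
\Phi_a&=\varphi_k(x_a)\,(1+\mathrm ig/N),\\
\mathcal J_{a,\mathbf e}&=\mathrm i\,\varphi_k(x_a)\,e^{\mathrm ip\cdot\mathbf e/(2N)}J_{\mathbf e},\\
\mathcal J_{a,b}&=\varphi_k(x_a)\,(\mathrm iJ_b+J'_b/N).
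\end{aligned}$$
The phase in the second line is that of the midpoint of the jump, so $\mathcal J_a$ is a flow. The first three identities of the proposition follow from Taylor's formula. Finally, since $\operatorname{div}J=0$,
$$N\operatorname{div}\mathcal J_a=\varphi_k(x_a)\big(-\psi+\operatorname{div}J'\big)+O(1/N)=\varphi_k(x_a)(\phi-\lambda_k)+O(1/N).\qquad∎$$
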